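\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[The Gaussian free field with variable speed]{The Gaussian free field with variable speed.\\ Extremal processes in all correlation regimes}
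\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centred maximum and the full extremal process of the two-dimensional scale-inhomogeneous discrete Gaussian free field converge in law, for every variance profile that has bounded variation and is bounded away from zero. No relation between the speed function and its concave hull is assumed. The limit is a cluster Cox process that depends only on the slopes of the speed function and of its hull at the two end points. Its intensity is a subcritical or critical Liouville measure, which is replaced by a stable subordination of that measure whenever the hull is not linear. For smooth, strictly decreasing profiles the centring contains an Airy correction of order $(\log N)^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

The extremes of a Gaussian field with correlations on many scales depend on how the variance is distributed among the scales. The standard model for this dependence is the variable speed branching Brownian motion (BBM) of Derrida and Spohn \cite{DS}. There the covariance of two particles is a function $A$, the \emph{speed function}, of the relative time at which they separate. Much of the interest in such models comes from the belief, recalled by Bovier and Hartung in \cite{BH2}, that trees predict the extremal structure of fields with no exact hierarchy, such as the two-dimensional Gaussian free field. In this paper we determine that structure for the free field with a general speed function.

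The model is due to Arguin and Zindy \cite{AZ} and Arguin and Ouimet \cite{AO}. Let $D=(0,1)^2$, $V_N=ND\cap\Z^2$ and $n=\log N$, and let $|\cdot|$ be the sup norm. For $U\subset\Z^2$, let $G_U(u,v)$ be $\pi/2$ times the expected number of visits to $v$ of simple random walk started at $u$ and killed on leaving $U$. The discrete Gaussian free field $\phi$ is the centred Gaussian field with covariance $G_{V_N}$. Its average at scale $s$ is
\begin{equation}
\phi_v(s)=\E\big[\phi_v\,\big|\,\phi_w:|w-v|\ge Ne^{-s}/2\big]\quad(0<s<n),\qquad \phi_v(n)=\phi_v .
\end{equation}
Let $\s:[0,1)\to(0,\infty)$ be right-continuous and of bounded variation. Let $\mu$ be the signed measure on $(0,1]$ with $\mu((q,1])=\s(q)$. The \emph{scale-inhomogeneous free field} is
\begin{equation}\label{psi}
\psi_v=\int_0^n\s(s/n)\,d\phi_v(s):=\int_{(0,1]}\phi_v(qn)\,\mu(dq),\qquad v\in V_N .
\end{equation}
Its speed function is $A(q)=\int_0^q\s^2$. Away from the boundary, two points at distance $N^{1-q}$ have covariance $nA(q)+O(1)$.

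On trees, the leading order of the maximum is determined by the concave hull of $A$ \cite{BK}. Bovier and Hartung constructed the extremal process for two speeds \cite{BH1} and in the \emph{weak correlation regime}, where $A$ lies strictly below its chord \cite{BH2}. Speed functions that approach the identity are treated in \cite{ABGH}. For strictly concave $A$, a correction of order $t^{1/3}$ was found by Fang and Zeitouni \cite{FZ} and made precise by Mallein \cite{Mal} and by Maillard and Zeitouni \cite{MZ}. The latter also proved convergence of the recentred maximum.

For the free field with constant $\s$, tightness of the maximum is due to Bramson and Zeitouni \cite{BZ2}, its convergence to Bramson, Ding and Zeitouni \cite{BDZ}, and the extremal process to Biskup and Louidor \cite{BL1,BL2,BL3}. For step functions $\s$, the leading order and the Gibbs measure were analysed in \cite{AZ,AO,Ou}, and Fels \cite{Fe} proved tightness. Fels and Hartung \cite{FH1,FH2} obtained the law of the maximum and the extremal process in the weak correlation regime. To our knowledge, no limit law has been proved for the free field when $A$ exceeds its chord, and for continuous decreasing $\s$ not even tightness. In these cases extremal points can separate at any intermediate scale, and the bounded terms of the covariance at all such scales affect the maximum. There is also no F-KPP equation to work with.

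\subsection{Results}

The limit is described by four numbers. Let $\s_0=\s(0)$, $\s_1=\s(1-)$ and
\begin{equation}
\bar\s_0^2=\sup_{0<q\le1}\frac{A(q)}q,\qquad \bar\s_1^2=\inf_{0\le q<1}\frac{A(1)-A(q)}{1-q}.
\end{equation}
The last two are the slopes of the concave hull of $A$ at $0$ and $1$. Set
\begin{equation}
\la_0=\frac2{\bar\s_0},\quad \la_1=\frac2{\bar\s_1},\quad \alpha=\frac{\la_0}{\la_1}\le1,\quad \g=\la_0\s_0\le2,\quad \g_1=\la_1\s_1\ge2 .
\end{equation}

Let $\Gamma$ be the continuum free field on $D$, the distributional limit of $\phi$. Let $Q_s(x)$ be the open square with centre $x$ and side $e^{-s}$. Let $\Gamma_s(x)$ be the average of $\Gamma$ with respect to harmonic measure on $\partial Q_s(x)$ seen from $x$. The \emph{Liouville measure} is
\begin{equation}\label{LQG}
Z_\g(dx)=\lim_{s\uparrow\infty}
\begin{cases}
e^{\g\Gamma_s(x)-\g^2s/2}\,dx,&\g<2,\\
(2s-\Gamma_s(x))\,e^{2\Gamma_s(x)-2s}\,dx,&\g=2.
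\end{cases}
\end{equation}
The limit exists in probability on compact subsets of $D$. Almost surely it has no atoms, charges every open set and does not charge a given line \cite{Be,DRSV,Po}. We also use that, for compact $\mathsf A\subset D$ and $s_0$ large,
\begin{equation}\label{barrier}
\sup_{x\in \mathsf A,\ s\ge s_0}\big(\Gamma_s(x)-2s\big)<\infty\quad\text{a.s.},
\end{equation}
see \cite{HRV,Po}. Given $\Gamma$, let $W$ be the random measure with
\begin{equation}\label{W}
\E\big[e^{-\int f\,dW}\,\big|\,\Gamma\big]=\exp\Big(-\int f^\alpha\,dZ_\g\Big),\qquad f\ge0 .
\end{equation}

Finally, let $\fa(z)$ be $\pi/2$ times the potential kernel of $\Z^2$, so that $\fa(z)=\log|z|+O(1)$. Let $\phi^0$ be the free field on $\Z^2$ pinned at the origin. Let $\nu^R_\theta$ be the law of $\phi^0+\theta\fa$ conditioned to be non-negative on $\{|z|\le R\}$, and put $\nu_\theta=\lim_{R\uparrow\infty}\nu^R_\theta$. This limit appears in \cite{BL2} for $\theta=2$ and in \cite{FH2} for $\theta>2$. Its existence also follows from Section \ref{sec.cluster}.

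\begin{theorem}\label{main}
Let $\s$ be of bounded variation with $\inf\s>0$. Define $m_N$ by $\P(\max_v\psi_v\le m_N)=\E e^{-Z_\g(D)}$. Then the following hold.
\begin{itemize}
\item[(i)] For all $y\in\R$,
\begin{equation}
\lim_{N\uparrow\infty}\P\Big(\max_{v\in V_N}\psi_v-m_N\le y\Big)=\E\exp\big(-Z_\g(D)\,e^{-\la_0y}\big).
\end{equation}
\item[(ii)] Jointly with $\phi\to\Gamma$, and for the vague topology on $\overline D\times(-\infty,\infty]$,
\begin{equation}
\sum_{v\in V_N}\delta_{(v/N,\;\psi_v-m_N)}\ \longrightarrow\ \sum_i\sum_{z\in\Z^2}\delta_{(x_i,\;y_i-\s_1\omega^i_z)}
\end{equation}
in law. Here $(x_i,y_i,\omega^i)$ are the atoms of a Cox process directed by
\[
W(dx)\otimes\la_1e^{-\la_1y}dy\otimes\nu_{\g_1}(d\omega).
\]
\item[(iii)] Consider binary BBM on $[0,n]$ with branching rate $2$ and variance $\s^2(s/n)$. If its maximum is tight around $\tilde m(n)$, then $m_N=\tilde m(n)+O(1)$. In particular, if $\s\in C^2([0,1])$ and $\s'<0$ on $[0,1]$, then
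\begin{equation}\label{airy}
m_N=2n\int_0^1\s-2^{-2/3}a_1\,n^{1/3}\int_0^1\s^{1/3}|\s'|^{2/3}-\frac{\s_1}2\log n+O(1),
\end{equation}
where $-a_1$ is the largest zero of the Airy function.
\end{itemize}
\end{theorem}

\begin{remark}
We have $\alpha=1$, and hence $W=Z_\g$, exactly when $A$ nowhere exceeds its chord. This includes the limits found in \cite{BL2,BL3} and \cite{FH1,FH2}, and the cases in which $A$ touches its chord. If $\alpha<1$, then $W=\sum_jw_j\delta_{x_j}$, where $(x_j,w_j)$ is Poisson with intensity proportional to $Z_\g(dx)\,w^{-1-\alpha}dw$. This is an atomic chaos of the type introduced in \cite{BJRV}. Infinitely many clusters then share each macroscopic location, and their heights form a two-level Ruelle cascade. For concave $A$ one has $\g=\g_1=2$ and $\alpha=\s_1/\s_0$.
\end{remark}

\begin{remark}
The centring $m_N$ is a quantile. We identify it only up to a bounded error, through (iii). Profiles that vanish or are unbounded are not covered.
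\end{remark}

\subsection{Outline of the proof}

We never compute the contribution of the intermediate scales. Instead, we show that it can only affect the centring.

In Section \ref{sec.loc} we compare $\psi$ with a tree, with errors that are bounded uniformly in the profile. The upper bound is a Gaussian comparison. The lower bound uses the modified branching random walk of \cite{BZ2}. It rests on the fact that on a tree a suitably weighted second moment is always sharp, which goes back to Lyons \cite{Ly} and to Benjamini, Pemantle and Peres \cite{BPP}. The comparison gives tightness. Applied to perturbed profiles, it also localises the paths of extremal points on the last scales.

Section \ref{sec.proof} reduces the theorem to two statements about subsequential limits. The first concerns the microscopic scales and is proved in Section \ref{sec.cluster}: a cluster is a Gibbs measure with a prescribed slope, and such a measure is unique. The second concerns the macroscopic scales and is proved in Section \ref{sec.macro}. It combines the Markov property of $\phi$, used as in \cite{BL3}, with an idea from \cite{MZ}: an unknown tail function is averaged against a universal density and so contributes only a constant. The stable measure $W$ appears when the two statements are matched. The estimates on the tree are proved in Section \ref{sec.aux}.

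\section{Localisation of extremal points}\label{sec.loc}

Constants $c,C$ may depend on $\s$, but not on $N$. We use two classical facts about Gaussian vectors.

(SF) If $X,Y$ are centred and $\E(X_i-X_j)^2\le\E(Y_i-Y_j)^2$ for all $i,j$, then $\E\max(X_i+c_i)\le\E\max(Y_i+c_i)$ for all constants $c_i$ \cite{Vi}. If also $\E X_i^2\le \E Y_i^2$, we may add an index with $X=Y=0$. This gives $\E(\max X-y)_+\le\E(\max Y-y)_+$.

(E) If $M$ is the maximum of a Gaussian vector and $\Phi$ is the normal distribution function, then $y\mapsto\Phi^{-1}(\P(M\le y))$ is concave \cite{Eh}. So if $\P(M>y)\ge c$ and $\P(M>y+C)\le c/2$, then $y-M$ has a Gaussian upper tail, with constants depending only on $c$ and $C$.

\subsection{A reference tree}

Let $\s_-=\frac12\inf\s$ and $\s_+=2\sup\s$. A \emph{profile} is a measurable function $\varsigma:[0,n]\to[\s_-,\s_+]$, and $\Sigma(s,t)=\int_s^t\varsigma^2$. Unless stated otherwise, $\varsigma(s)=\s(s/n)$.

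Let $\TT=\{0,\log2,2\log2,\dots\}$. The \emph{tree started at} $t\in\TT$ begins with one particle at the origin at time $t$. Each particle splits into four at every time in $\TT\cap[t,n)$. In between, the particles perform independent Brownian motions with variance $\varsigma^2$. We write $T_i(\cdot)$ for the path of leaf $i$, and
\[
M_t=\max_iT_i(n),\qquad F^\beta_t=\frac1\beta\log\sum_ie^{\beta T_i(n)},\qquad m=\E M_0 .
\]
Suppose this tree has $J$ generations, with variances $s_1,\dots,s_J$. The associated \emph{modified branching random walk} is $\xi=\xi^1+\dots+\xi^J$ on $\{1,\dots,2^J\}^2$, where the $\xi^j$ are independent centred Gaussian fields with
\[
\E\xi^j_u\xi^j_v=s_j\prod_{i=1,2}\big(1-2^{j-J}|u_i-v_i|\big)_+ .
\]

The next five lemmata are proved in Section \ref{sec.aux}. The first three hold uniformly over all profiles.

\begin{lemma}\label{L.tight}
$\P(|M_t-\E M_t|>z)\le Ce^{-cz}$ and $|\E M_t-\E M_{t+\log2}|\le C$.
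\end{lemma}

\begin{lemma}\label{L.free}
Suppose that $\beta_0^2\,\Sigma(s,n)\ge4(n-s)$ for all $s$, and let $\beta>\beta_0$. Then, for fixed $t$ and uniformly in $y$,
\[
\E(F_t^\beta-y)_+\le C_{\beta_0,\beta}\,\E(M_t-y)_++o(1),\qquad n\uparrow\infty .
\]
\end{lemma}

One can always take $\beta_0=2/\s_-$. For $\varsigma(s)=\s(s/n)$ one can take $\beta_0=\la_1$.

\begin{lemma}\label{L.cap}
$\P(\max\xi>y)\ge c\,\P(M_t>y)$ for all $y$. If $M^{\rm BBM}$ is the maximum of binary BBM on $[0,n]$ with rate $2$ and variance $\varsigma^2$, then $c\,\P(M_0>y)\le\P(M^{\rm BBM}>y)\le C\,\P(M_0>y)$.
\end{lemma}

\begin{lemma}\label{L.resp}
Fix $\ell\ge1$ and $\eta\in(0,\frac12)$. Let $M_0^\eta$ be the maximum for the profile obtained by multiplying $\s(s/n)$ by $1-\eta$ on $[n-\ell,n]$. Then
\[
\limsup_{n\uparrow\infty}\,(\E M_0^\eta-m)\le-\la_1(\eta-\eta^2/2)\,\s_1^2\,\ell .
\]
\end{lemma}

\begin{lemma}\label{L.top}
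Let $\kappa_r=\sqrt r$ if $\g=2$, and $\kappa_r=1$ if $\g<2$. There is a constant $C$ such that, for all large $r\in\TT$ and all $z\in\R$,
\begin{equation}\label{Xi}
\limsup_{n\uparrow\infty}\P(M_r>m-\s_0z)\le\Xi_r(z):=C\kappa_r\exp\Big(\g z-\big(2+\tfrac{\g^2}2\big)r+\frac{C|z-\g r|}{\sqrt r}\Big).
\end{equation}
\end{lemma}

\subsection{Comparison with the free field}

Put $k(u,v)=\log_+\big(N/(|u-v|\vee1)\big)$ and $b(u)=\log\big(N/\mathrm{dist}(u,V_N^c)\big)$.

\begin{lemma}\label{L.cov}
Uniformly in $u,v,s,t$,
\begin{equation}\label{cov}
\Cov(\phi_u(s),\phi_v(t))=\big(s\wedge t\wedge k(u,v)-b(u)\big)_++O(1).
\end{equation}
\end{lemma}

\begin{proof}
For a lattice rectangle $U\ni u$, comparison with an inscribed square and with a half-plane gives
\[
G_U(u,w)=\log_+\frac{\mathrm{dist}(u,U^c)}{|u-w|\vee1}+O(1).
\]
If $U=\{w\in V_N:|w-u|<Ne^{-s}/2\}$, the Markov property then yields
\[
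\Cov(\phi_u(s),\phi_w)=G_{V_N}(u,w)-G_U(u,w)=(s\wedge k(u,w)-b(u))_++O(1).
\]
Let $t\ge s$. Then $\phi_v(t)$ is an average of values $\phi_w$ with $|w-v|\le Ne^{-s}/2+1$. For such $w$ we have $s\wedge k(u,w)=s\wedge k(u,v)+O(1)$. This proves \eqref{cov} for $t\ge s$. The right-hand side is symmetric in $u,v$ up to $O(1)$, because $b(v)=b(u)+O(1)$ whenever $k(u,v)>b(u)+1$.
\end{proof}

Integrating \eqref{cov} against $\mu\otimes\mu$ gives
\begin{equation}\label{covpsi}
\Cov(\psi_u,\psi_v)=\Sigma\big(b(u),\,b(u)\vee k(u,v)\big)+O(1).
\end{equation}
The error depends on $\mu$ only through its total variation.

Suppose that the tree started at $t$ has $J$ generations. Let $X$ be a centred Gaussian field indexed by a subset of a lattice square with $4^J$ points. We call $X$ \emph{$(t,\tau)$-dominated} if
\[
\E(X_u-X_v)^2\le2\Sigma(k(u,v),n)+2\tau,\qquad \E X_u^2\le\Sigma(t,n)+\tau .
\]
By \eqref{covpsi}, $\psi$ is $(0,C)$-dominated. A direct computation shows that $\xi$ is $(t,C)$-dominated.

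\begin{lemma}\label{L.upper}
Let $X$ be $(t,\tau)$-dominated, and let $\mathbf e$ be an independent standard exponential variable. For all $\beta>0$ and all $y$,
\[
\E(\max X-y)_+\le\E\big(F_t^\beta+\beta(\tau+C)/2+\mathbf e/\beta-y\big)_+ .
\]
Here the sum in $F_t^\beta$ may be restricted to the leaves that code the index set of $X$.
\end{lemma}

\begin{proof}
Code the points of the square by leaves, using their binary digits. The leaves coding $u$ and $v$ separate before time $k(u,v)+C$. So (SF) applies to $X$ and $Y_u=T_u(n)+\sqrt{\tau+C}\,g_u$, where the $g_u$ are independent standard Gaussians. By Markov's inequality,
\[
\P\big(\max Y>F_t^\beta+\beta(\tau+C)/2+z\,\big|\,T\big)\le e^{-\beta z}.\qedhere
\]
\end{proof}

Together with Lemmata \ref{L.tight} and \ref{L.free}, this shows that every $(0,\tau)$-dominated field satisfies
\begin{equation}\label{upper}
\E\big(\max X-m-\beta\tau/2\big)_+\le C_\beta\qquad\text{for all }\beta>\la_1 .
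\end{equation}

\begin{proposition}\label{P.loc}
Fix $K>0$ and let $\HH_K=\{v:\psi_v\ge m-K\}$.
\begin{itemize}
\item[(i)] The sequences $\max\psi-m$ and $|\HH_K|$ are tight.
\item[(ii)] If $U_N\subset V_N$ is deterministic and $|U_N|\le\delta N^2$, then $\limsup_N\P(\HH_K\cap U_N\neq\emptyset)$ is bounded by a quantity that tends to $0$ with $\delta$.
\item[(iii)] Let $\chi$ be a centred field on a subset of $V_N$, jointly Gaussian with $\psi$. Suppose that $\Var\chi_u\le\e_N$ and $|\Cov(\chi_u,\psi_v)|\le\e_N$. Then $\max_{\HH_K}|\chi|$ is tight if $\e_N$ is bounded, and tends to $0$ in probability if $\e_N\to0$.
\item[(iv)] For every $\e>0$,
\[
\lim_{\ell\uparrow\infty}\limsup_{N\uparrow\infty}\P\big(\exists v\in\HH_K:|\phi_v-\phi_v(n-\ell)-\g_1\ell|>\e\ell\big)=0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \eqref{upper}, $\E(\max\psi-m)_+\le C$. For the lower bound fix a large $t\in\TT$, and let $\xi$ be associated with the tree started at $t$. By Lemmata \ref{L.tight} and \ref{L.cap}, $\P(\max\xi>\E M_t-C)\ge c$. By Lemmata \ref{L.free} and \ref{L.upper}, $\P(\max\xi>\E M_t+C')\le c/2$. Hence (E) gives $\E\max\xi\ge\E M_t-C\ge m-C_t$.

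Now dilate the index set of $\xi$ by the factor $e^t/8$ and place it at the centre of $V_N$. The dilation lowers $k(u,v)$ by $t-O(1)$. By \eqref{covpsi}, for distinct points,
\[
\E(\psi_{u'}-\psi_{v'})^2\ge\E(\xi_u-\xi_v)^2+2\s_-^2t-C,
\]
where $u',v'$ are the images of $u,v$. For $t$ large, (SF) gives $\E\max\psi\ge m-C$. Thus $\E|\max\psi-m|\le C$.

Next let $g$ be a field of independent standard Gaussians. On $\{\HH_K\ne\emptyset\}$ we have
\[
\E[(\max(\psi+g)-m)_+\mid\psi]\ge c\sqrt{\log|\HH_K|}-K .
\]
By \eqref{upper}, the left-hand side has bounded mean.

(ii) Restricting $F_0^\beta$ to the leaves that code $U_N$ adds $\beta^{-1}\log\mathsf g$ to it, where $\mathsf g\le1$ is the Gibbs weight of these leaves. By symmetry, $\E\mathsf g\le\delta$. Moreover $\E(F_0^\beta-m-z)_+\le Ce^{-cz}+o(1)$. Now apply Lemma \ref{L.upper} with $y=m-K-1$.

(iii) Let $a=\e_N^{-1/2}\wedge\e_N^{-1}$. The fields $\psi\pm a\chi$ are $(0,C)$-dominated. So $(\max_v(\psi_v+a|\chi_v|)-m)_+$ is tight by \eqref{upper}.

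(iv) Let $\Delta_v=\phi_v-\phi_v(n-\ell)$ and $\eta\in(0,\frac12)$. The fields $\psi\pm\eta\s_1\Delta$ have the form \eqref{psi}, with measures whose total variation is bounded uniformly in $\ell$. For large $N$, the field $\psi+\eta\s_1\Delta$ is therefore $(0,\tau)$-dominated with $\tau=(2\eta+\eta^2)\s_1^2\ell+C$. The field $\psi-\eta\s_1\Delta$ is $(0,C)$-dominated with respect to the profile of Lemma \ref{L.resp}. We apply \eqref{upper} to the first field, and Lemmata \ref{L.tight}, \ref{L.free}, \ref{L.resp} and \ref{L.upper} to the second. This gives, simultaneously for all $v\in\HH_K$,
\[
\la_1\s_1(1-\eta/2)\ell-R/\eta\le\Delta_v\le\beta\s_1(1+\eta/2)\ell+R/\eta .
\]
Here $R\ge0$ is random, and $\limsup_N\E R$ is bounded uniformly in $\ell$. Let $\ell\uparrow\infty$, and then $\eta\downarrow0$ and $\beta\downarrow\la_1$.
\end{proof}

We record two consequences of (iii). First, choose $r_N\uparrow\infty$ so slowly that $r_N=o(n)$ and $r_N|\mu|((0,r_N/n])\to0$, and set
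\begin{equation}\label{filter}
(\mathcal K\phi)_v=\int\phi_v(qn\vee r_N)\,\mu(dq).
\end{equation}
By \eqref{cov}, the field $\chi=\psi-\mathcal K\phi$ satisfies (iii) with $\e_N\to0$. The proof of (iii) also applies with $\mathcal K\phi$ in place of $\psi$. Hence $\psi$ and $\mathcal K\phi$ have the same limiting extremal processes.

Second, let $\omega^v_z=\phi_v-\phi_{v+z}$. For fixed $z$, $\max_{\HH_K}|\omega^v_z|$ is tight, and
\begin{equation}\label{grad}
\max_{v\in\HH_K}\big|\psi_v-\psi_{v+z}-\s_1\omega^v_z\big|\to0\quad\text{in probability.}
\end{equation}
To see this, we may assume by (ii) that $v/N$ stays in a compact subset of $D$. The expression inside the modulus equals $\int_{q<1}(\phi_v(qn)-\phi_{v+z}(qn))\,\mu(dq)$. The covariance of the integrand with $\phi_w$ is bounded, by \eqref{cov}. For fixed $q\in(0,1)$ it is $O(L^{-1}\log L)$, where $L=N^{1-q}$, uniformly in $w$. Indeed, the exit distribution of a square of side $L$ has weights $O(1/L)$, and the gradient of $G_{V_N}(\cdot,w)$ at $u$ is $O(1/(1+|u-w|))$ in the bulk. By dominated convergence, (iii) applies with $\e_N\to0$.

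\section{Proof of Theorem \ref{main}}\label{sec.proof}

By Proposition \ref{P.loc}, every subsequence has a further subsequence along which
\[
\Big(\phi,\ \sum_v\delta_{(v/N,\;\psi_v-m,\;\omega^v)}\Big)\longrightarrow(\Gamma,\widehat\EE)
\]
in law. The point process $\widehat\EE$ lives on $D\times\R\times\R^{\Z^2}$. It is non-empty, it has finitely many atoms above any height, and it has no atom on a given line. Let $\EE$ be its projection to $D\times\R$.

By \eqref{grad}, $\widehat\EE$ is invariant under the re-rootings
\[
(x,y,\omega)\mapsto(x,\ y-\s_1\omega_z,\ \omega_{z+\cdot}-\omega_z),\qquad z\in\Z^2 .
\]
So $\widehat\EE$ is a union of orbits, which we call \emph{clusters}. Since only finitely many atoms lie above any height, $\omega_z\to\infty$ as $|z|\to\infty$. Each cluster therefore has a highest atom, characterised by $\omega\ge0$. It is unique by \eqref{quasi} below. Let $\LL$ be the process of these highest atoms. The theorem follows from two propositions, whose proofs occupy the next two sections.

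\begin{proposition}\label{P.cluster}
Let $a\in\R$. Condition on $\Gamma$ and on the number and the positions of the atoms of $\LL$ with height above $a$. Then the pairs $(y-a,\omega)$ of these atoms are independent, with law $\la_1e^{-\la_1y}\one_{y>0}\,dy\otimes\nu_{\g_1}$.
\end{proposition}

\begin{proposition}\label{P.macro}
There is a constant $c_*\in(0,\infty)$, possibly depending on the subsequence, with the following property. For disjoint dyadic squares $\mathsf A_1,\dots,\mathsf A_p$ with closures in $D$, and for $y_1,\dots,y_p\in\R$,
\[
\P\big(\EE(\mathsf A_j\times(y_j,\infty))=0\text{ for all }j\,\big|\,\Gamma\big)=\exp\Big(-c_*\sum_jZ_\g(\mathsf A_j)\,e^{-\la_0y_j}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f=\sum_j\one_{\mathsf A_j}(x)f_j(y,\omega)$, where the $f_j$ take values in $[0,\infty]$ and vanish below some height. Put
\[
\hat f(x)=\int\big(1-e^{-f(x,y,\omega)}\big)\la_1e^{-\la_1y}\,dy\,\nu_{\g_1}(d\omega).
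\]
For all sufficiently negative $a$, Proposition \ref{P.cluster} gives
\[
\E\big[e^{-\LL(f)}\,\big|\,\Gamma\big]=\E\Big[\prod_{i:\,y_i>a}\big(1-e^{\la_1a}\hat f(x_i)\big)\,\Big|\,\Gamma\Big].
\]
So the Laplace functional depends on $f$ only through $\hat f$. Choose $y_j$ such that $\hat f=e^{-\la_1y_j}$ on $\mathsf A_j$. We may then replace $f_j$ by $\infty\cdot\one_{y>y_j}$, and Proposition \ref{P.macro} gives
\[
\E\big[e^{-\LL(f)}\,\big|\,\Gamma\big]=\exp\Big(-c_*\int\hat f^{\,\alpha}\,dZ_\g\Big).
\]
By \eqref{W}, $\LL$ is the Cox process in (ii), shifted upwards by $\la_0^{-1}\log c_*$.

In particular, $Z_\g(D)<\infty$, and $\P(\max\psi\le m+y)\to\E\exp(-c_*Z_\g(D)e^{-\la_0y})$. This limit is continuous and strictly increasing in $y$. Hence $m_N-m\to\la_0^{-1}\log c_*$ along the subsequence. With the centring $m_N$ the limit does not depend on the subsequence, which proves (i) and (ii).

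The argument also shows that $m_N=m+O(1)$. If $M^{\rm BBM}-\tilde m(n)$ is tight, then $\tilde m(n)=m+O(1)$ by Lemmata \ref{L.tight} and \ref{L.cap}. Finally, \cite[Theorem 1.1]{MZ} concerns BBM with mean population $e^{t/2}$ and variance $\s^2(t/T)$, for $\s$ as in (iii). It states that the maximum at time $T$ is tight around
\[
T\int\s-2^{-1/3}a_1T^{1/3}\int\s^{1/3}|\s'|^{2/3}-\s_1\log T .
\]
Taking $T=4n$ and dividing space by $2$ gives \eqref{airy}.
\end{proof}

\section{Proof of Proposition \ref{P.cluster}}\label{sec.cluster}

Let $\Lambda_\ell=\{z:|z|<e^\ell/2\}$ and $G_\ell=G_{\Lambda_\ell}$. Let $\bar\omega(\ell)$ be the average of $\omega$ under the exit distribution of $\Lambda_\ell$ from $0$. Then $\overline{\omega^v}(\ell)=\phi_v-\phi_v(n-\ell)$. By Proposition \ref{P.loc}(iv), there is a deterministic sequence of $\ell$'s along which, almost surely, every atom of $\widehat\EE$ satisfies
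\begin{equation}\label{slope}
\bar\omega(\ell)/\ell\to\g_1 .
\end{equation}
In this section $\ell\uparrow\infty$ along that sequence.

\subsection{Uniqueness of the cluster law}

\begin{lemma}\label{L.unique}
Let $\nu$ be a probability measure on $\{\omega:\omega_0=0,\ \omega\ge0\}$ under which $\bar\omega(\ell)/\ell\to\theta$ almost surely. Suppose that, for each $\ell$ and given $\omega$ outside $\Lambda_\ell$, the field on $\Lambda_\ell\setminus\{0\}$ is a free field with these boundary values, conditioned to be non-negative. Then $\nu=\lim_R\nu^R_\theta$.
\end{lemma}

\begin{proof}
Let $H$ be the harmonic extension to $\Lambda_\ell$ of the boundary values. Without the positivity constraint, the field in $\Lambda_\ell$ has mean
\[
h_\ell(w)=H(w)-\bar\omega(\ell)\,G_\ell(0,w)/G_\ell(0,0).
\]
Its covariance $G_{\Lambda_\ell\setminus\{0\}}$ increases to the covariance $G^0$ of $\phi^0$. Since $H\ge0$, we have $|H(w)-\bar\omega(\ell)|\le C_we^{-\ell}\bar\omega(\ell)$. Also $G_\ell(0,0)=\ell+O(1)$ and $G_\ell(0,0)-G_\ell(0,w)\to\fa(w)$. Hence $h_\ell\to\theta\fa$ pointwise, almost surely.

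A free field conditioned to be non-negative on a finite set satisfies the FKG inequality. So enlarging the set increases the field stochastically. It follows that $\nu^R_\theta$ increases with $R$. Letting $\ell\uparrow\infty$, it also follows that $\nu^R_\theta\preceq\nu$. Thus $\nu_\theta=\lim_R\nu_\theta^R$ exists and $\nu_\theta\preceq\nu$. The one-site marginals of $\nu_\theta$ are limits of log-concave laws, so they have finite means.

It remains to show that $\E_\nu\omega_w\le\E_{\nu_\theta}\omega_w$. Let $\varrho_z(\omega)$ be the density at $0+$ of $\omega_z$ given its four neighbours, under the constraint $\omega_z\ge0$. It is a non-negative decreasing function of $\omega$. Consider a free field with mean $h$ and covariance $G$, conditioned to be non-negative on a finite set $S$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\E\omega_w=h(w)+\sum_{z\in S}G(w,z)\,\E\varrho_z .
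\end{equation}
Apply \eqref{ibp} to $\nu$ in $\Lambda_\ell$, conditionally on the outside, and let $\ell\uparrow\infty$. By Fatou's lemma and $\nu_\theta\preceq\nu$,
\[
\E_\nu\omega_w\le\theta\fa(w)+\sum_{z\ne0}G^0(w,z)\,\E_\nu\varrho_z\le\theta\fa(w)+\sum_{z\ne0}G^0(w,z)\,\E_{\nu_\theta}\varrho_z .
\]
Next apply \eqref{ibp} to $\nu^R_\theta$. Since $\nu^R_\theta\preceq\nu_\theta$,
\[
\E_{\nu_\theta}\omega_w\ge\E_{\nu_\theta^R}\omega_w\ge\theta\fa(w)+\sum_{0<|z|\le R}G^0(w,z)\,\E_{\nu_\theta}\varrho_z .
\]
Letting $R\uparrow\infty$ gives the required inequality. Stochastically ordered laws with the same finite means coincide.
\end{proof}

\subsection{Resampling one cluster}

For an atom $(x,y,\omega)$ of $\widehat\EE$, let $\widehat\EE'$ be $\widehat\EE$ with the cluster of that atom removed. Define the $\s$-finite Campbell measure
\[
\mathbb C(E)=\E\sum_{(x,y,\omega)\in\widehat\EE}\one_E(y,\omega,x,\widehat\EE',\Gamma).
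\]
For finitely supported $f:\Z^2\to\R$, let $T_f$ map $(y,\omega)$ to $(y+\s_1f_0,\ \omega+f_0-f)$ and leave the other coordinates fixed. We claim that
\begin{equation}\label{quasi}
\mathbb C(T_fE)=\int_E\exp\Big(\frac1{2\pi}\langle\nabla f,\nabla\omega\rangle-\frac1{4\pi}\langle\nabla f,\nabla f\rangle\Big)\,d\mathbb C ,
\end{equation}
where $\langle\cdot,\cdot\rangle$ denotes the sum over edges.

The density of $\phi$ is proportional to $\exp(-\frac1{4\pi}\langle\nabla\phi,\nabla\phi\rangle)$. So, for a site $v$ in the bulk, the shift $\phi\mapsto\phi+f(\cdot-v)$ multiplies this density by the exponential in \eqref{quasi}, evaluated at $\omega=\omega^v$. The shift changes $\phi_w(s)$ by $O(e^{s-n})$, uniformly in $w$. By dominated convergence in \eqref{psi}, it changes $\psi$ by $\s_1f(\cdot-v)+o(1)$, uniformly. In the limit it therefore acts as $T_f$ on the cluster of $v$, and it does not affect the other clusters or $\Gamma$.

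Now sum over $v$ against a bounded continuous function of the atom, of the whole process and of $\Gamma$. We take functions that vanish unless $x$, $y$ and the coordinates of $\omega$ near the support of $f$ lie in compact sets, and the number of atoms above some lower level is bounded. The sums are then bounded, so we may let $N\uparrow\infty$. Such functions determine both sides of \eqref{quasi}, and the claim follows.

By \eqref{quasi}, the coordinates $\omega_z$, $z\ne0$, are absolutely continuous. In particular, each cluster has a unique highest atom.

Restrict $\mathbb C$ to $E_a=\{y>a,\ \omega\ge0\}$. If $\widehat\EE'$ is required to have at most $p$ clusters reaching above $a$, the total mass is at most $p+1$. So we can condition on $(x,\widehat\EE',\Gamma)$ and obtain probability measures $P$ on $E_a$.

We first identify the law of $\omega$. Use \eqref{quasi} for all $f$ supported in $\Lambda_\ell\setminus\{0\}$. It says that $\mathbb C$, divided by the Gaussian density, is translation invariant in these coordinates. Together with \eqref{slope}, this shows that the law of $\omega$ given $y$ under $P$ satisfies the hypotheses of Lemma \ref{L.unique}. Hence it equals $\nu_{\g_1}$.

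To identify the law of $y$, take $b>0$ and $f=b\,G_\ell(0,\cdot)/G_\ell(0,0)$. Since $f\le f_0=b$, we have $T_fE_a\subset E_{a+\s_1b}$. Conversely, almost every point of $E_{a+\s_1b}$ lies in $T_fE_a$ once $\ell$ is large. Indeed, $\omega_z>0$ for $z\ne0$ and $\omega_z\to\infty$, while $f_0-f$ is bounded by $b$ and tends to $0$ pointwise. On $E_a$, the exponential in \eqref{quasi} equals
\[
\exp\Big(-\frac{b\,\bar\omega(\ell)+b^2/2}{G_\ell(0,0)}\Big).
\]
This is at most $1$, and it converges to $e^{-\g_1b}$ by \eqref{slope}. So $P(y>a+\s_1b)=e^{-\g_1b}=e^{-\la_1\s_1b}$.

We have shown the following. Label the atoms of $\LL$ above $a$ in uniformly random order. Then each pair $(y-a,\omega)$ has the asserted law, conditionally on its position, on all other atoms and on $\Gamma$. This proves the proposition. \qed

\section{Proof of Proposition \ref{P.macro}}\label{sec.macro}

\subsection{The Markov property of the limit}

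Let $Q$ be an open square with closure in $D$. Write $\Gamma=\Gamma^Q+H^Q$, where $\Gamma^Q$ is a free field in $Q$ and $H^Q$ is independent of $\Gamma^Q$ and harmonic in $Q$. Let $\EE^Q$ consist of the points $(x,y-\s_0H^Q(x))$, where $(x,y)\in\EE$ and $x\in Q$. Let $\FF_Q$ be generated by $H^Q$ and by the atoms of $\EE$ outside $\overline Q$. We write $\max_B\EE$ for the largest height of an atom located in $B$.

\begin{lemma}\label{L.markov}
The pair $(\Gamma^Q,\EE^Q)$ is independent of $\FF_Q$. Up to translation, its law depends only on the side of $Q$. If $Q=Q_r(x)$ with $r\in\TT$ large, and $B$ is the concentric square of half the side, then
\[
\P\big(\max\nolimits_B\EE^Q>-\s_0z\big)\le\Xi_r(z),
\]
with a larger constant in \eqref{Xi}.
\end{lemma}

\begin{proof}
We may replace $\psi$ by $\mathcal K\phi$. In the bulk, $\mathcal K$ is a translation invariant linear map of range $o(N)$, and it multiplies harmonic functions by $\s_0$. Decompose $\phi=\phi^Q+h^Q$ in a lattice approximation of $NQ$. On compact subsets of $Q$ we have $\mathcal K\phi=\mathcal K\phi^Q+\s_0h^Q$. On compact subsets of $D\setminus\overline Q$ the field $\mathcal K\phi$ does not depend on $\phi^Q$. Moreover, $h^Q\to H^Q$ locally uniformly in $Q$, jointly with $\phi\to\Gamma$. Thus $\EE^Q$ is the limiting extremal process of $\mathcal K\phi^Q$. The first two assertions follow.

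On $NB$, the increments of $\mathcal K\phi^Q$ are smaller than those of $\mathcal K\phi$. Its variance is $\Sigma(0,n)-\s_0^2r+O(1)=\Sigma(r,n)+O(1)$. So it is $(r,C)$-dominated, with $C$ independent of $r$. Lemmata \ref{L.upper} and \ref{L.free}, with a large $\beta$, bound the probability in question by
\[
C\limsup_n\E\big(M_r+C+\mathbf e/\beta-m+\s_0z\big)_+ .
\]
We now integrate \eqref{Xi}, which Lemma \ref{L.tight} permits. For large $r$, the logarithmic derivative of $\Xi_r$ lies in $[\g/2,2\g]$. So the integration only changes the constant.
\end{proof}

Fix $y\in\R$ and a small dyadic square $\mathsf A$ with closure in $D$. Let $\NN$ be the number of distinct positions in $\mathsf A$ that carry an atom of $\EE$ above $y$.

\begin{lemma}\label{L.mean}
There is a constant $c_*\in[0,\infty)$, independent of $\mathsf A$ and $y$, such that $\E[\NN\mid\Gamma]=c_*e^{-\la_0y}Z_\g(\mathsf A)$.
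\end{lemma}

\begin{proof}[Proof of Proposition \ref{P.macro}]
Tile the squares $\mathsf A_j$ by small dyadic squares $B$. For $B\subset\mathsf A_j$, let $p_B=\P(\max_B\EE>y_j\mid\Gamma)$. By Lemma \ref{L.markov} these events are independent given $\Gamma$. So the probability we want is $\prod_B(1-p_B)$.

Now refine the tiling. By Lemma \ref{L.mean}, $p_B\le c_*e^{-\la_0y_j}Z_\g(B)$. Since $Z_\g$ has no atoms, $\max_Bp_B\to0$. By monotone convergence and Lemma \ref{L.mean}, $\sum_Bp_B\to c_*\sum_je^{-\la_0y_j}Z_\g(\mathsf A_j)$. This proves the formula. Finally $c_*>0$, because $\EE$ is non-empty.
\end{proof}

\subsection{Proof of Lemma \ref{L.mean}}

Choose $s_0$ such that $\overline{Q_{s_0}(x)}\subset D$ for all $x\in\mathsf A$. By additivity we may assume that $\mathsf A$ has side at most $e^{-s_0}$. For $x\in\mathsf A$ and an integer $K$, put
\[
S_s=\Gamma_s(x),\qquad \FF_s=\FF_{Q_s(x)},\qquad e_s=e^{\g S_s-\g^2s/2},\qquad Y_s=2s+K+y/\s_0-S_s .
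\]
The process $S$ is a Brownian motion in the filtration $(\FF_s)$. Under the measure $\widetilde\P$ obtained by tilting with the martingale $e_s$, the process $Y$ is a Brownian motion with drift $a=2-\g$.

Let $U(w)=w$ if $a=0$, and $U(w)=1-e^{-2aw}$ if $a>0$. Let $I_{s,t}$ be the indicator of the event that $Y\ge0$ on $[s,t]$. Then
\[
\mathsf m_s(x)=e_s\,U(Y_s)\,I_{s_0,s}
\]
is a martingale.

For large $r\in\TT$, tile $\mathsf A$ by squares $B$ of side $e^{-r}/2$. In any quantity attached to a tile, $x$ is the centre of that tile. Define
\[
J_B=I_{s_0,r}\,\one\big\{\max\nolimits_B\EE^{Q_{r/2}(x)}+\s_0S_{r/2}>y\big\},\qquad \NN_r=\sum_BJ_B,\qquad \mathsf Z_r=\int_{\mathsf A}\mathsf m_r(x)\,dx .
\]
For $k\le r$, let $O_k=\sup_B|H^{Q_k(x)}-S_k|$. By the gradient estimate for harmonic functions, $O_k$ has Gaussian tails on the scale $e^{k-r}$. The same holds under $\widetilde\P$. In particular, $\max_BO_{r/2}\to0$ in probability, and $\P(\max_BO_{r/2}>1)$ decays faster than any exponential in $r$.

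Let $\Omega_K$ be the event that $Y_s\ge0$ for all $x\in\mathsf A$ and $s\ge s_0$. By \eqref{barrier}, $\P(\Omega_K)\uparrow1$. On $\Omega_K$,
\begin{equation}\label{conv}
\NN_r\to\NN\quad\text{and}\quad\mathsf Z_r\to Z_\g(\mathsf A)\quad\text{in probability.}
\end{equation}
The first limit holds because $\EE$ has no atom on a dyadic line, and none at height $y$ by Proposition \ref{P.cluster}. The second follows from \eqref{LQG}. Indeed, on $\Omega_K$ the two integrands differ by at most $Ce_re^{-2aY_r}I_{s_0,r}$, and the mean of this tends to $0$.

\medskip
\noindent\emph{Step 1: one-point bounds.} Let $y'=y-\s_0$ and $s_0\le k\le r$. In this proof, constants may depend on $K$, $y$ and $\mathsf A$. By Lemma \ref{L.markov},
\[
\P(\max\nolimits_B\EE>y'\mid\FF_r)\le\Xi_r(S_r+O_r-y'/\s_0).
\]
Moreover $O_r\le O_k+O'$, where $O'$ is the oscillation produced by $\Gamma^{Q_k(x)}$. It is independent of $\FF_k$. Tilting and applying the Cauchy--Schwarz inequality, we obtain
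\begin{equation}\label{one.a}
\P(\max\nolimits_B\EE>y'\mid\FF_k)\le\Theta_k:=C|B|\,\kappa_r\,e_k\exp\Big(\frac{C|S_k-\g k|}{\sqrt r}+CO_k\Big).
\end{equation}
If $\g=2$, the barrier improves this to
\begin{equation}\label{one.b}
\E\big[I_{k,r}\one\{\max\nolimits_B\EE>y'\}\,\big|\,\FF_k\big]\le\Theta_k\,\frac{1+|Y_k|}{\sqrt{1+r-k}} .
\end{equation}
To prove \eqref{one.b}, keep the barrier up to $k'=(k+r)/2$ and apply \eqref{one.a} at $k'$. The part of $O_{k'}$ produced by $\Gamma^{Q_k(x)}$ has Gaussian tails on the scale $e^{-(r-k)/2}$. So it can be replaced by $1$, with an error smaller than the right-hand side of \eqref{one.b}. It remains to use the following consequence of the reflection principle, valid for $T\le r$ and $w\ge0$:
\[
\widetilde\E_w\big[e^{CY_T/\sqrt r};\ Y\ge0\text{ on }[0,T]\big]\le C'(1+w)(1+T)^{-1/2}e^{Cw/\sqrt r}.
\]

\medskip
\noindent\emph{Step 2: $\NN_r$ and $\mathsf Z_r$ are bounded in $L^2$.} Let $\hat J_B=I_{s_0,r}\one\{\max_B\EE>y'\}$. On $\{O_{r/2}\le1\}$ we have $J_B\le\hat J_B$. Since $\NN_r\le Ce^{2r}$, it suffices to bound $\E(\sum_B\hat J_B)^2$. By Step 1, $\E\hat J_B\le C|B|$. This handles pairs of tiles within distance $Ce^{-r}$.

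Let the centres of $B$ and $B'$ satisfy $e^{-k-1}<|x-x'|\le e^{-k}$, with $k+1\le r$. The squares $Q_{k+1}(x)$ and $Q_{k+1}(x')$ are disjoint. Both are contained in $Q_{k-2}(x)\cap Q_{k-2}(x')$. Drop the barrier on $(k-2,k+1)$ and condition on the field outside the two small squares. By Lemma \ref{L.markov},
\[
\E\hat J_B\hat J_{B'}\le\E f_Bf_{B'}\le\tfrac12(\E f_B^2+\E f_{B'}^2),
\]
where
\[
f_B=I_{s_0,k-2}\,\E\big[I_{k+1,r}\one\{\max\nolimits_B\EE>y'\}\,\big|\,\FF_{k+1}\big].
\]
Note that $f_B=0$ unless $Y_{k+1}\ge0$.

If $\g<2$, a Gaussian computation gives $\E[e_k^2;Y_k\ge0]\le Ce^{(2-c)k}$. By \eqref{one.a} and H\"older's inequality, $\E f_B^2\le C|B|^2e^{(2-c')k}$.

If $\g=2$, then $e_k^2=Ce^{2k}e^{-2Y_k}e_k$. For every $\theta>0$, the reflection principle gives
\[
\widetilde\E\big[e^{-\theta Y_{k+1}}I_{s_0,k-2};\,Y_{k+1}\ge0\big]\le Ck^{-3/2}.
\]
We use \eqref{one.b}, and remove the oscillation by H\"older's inequality. This gives
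\[
\E f_B^2\le C|B|^2e^{2k}\,\frac{r}{1+r-k}\,k^{-4/3}.
\]

There are at most $Ce^{-2k}|B|^{-2}$ pairs with a given $k$. In both cases the sum over $k\le r$ is therefore bounded. The proof for $\mathsf Z_r$ is the same, with $f_B/|B|$ replaced by $I_{s_0,k-2}\,e_{k+1}U(Y_{k+1})\one\{Y_{k+1}\ge0\}$. Points closer than $e^{-r}$ are handled by the Cauchy--Schwarz inequality.

\medskip
\noindent\emph{Step 3: first moments.} Given $\FF_{r/2}$, both the barrier on $[r/2,r]$ and the height condition in $J_B$ depend on the past only through $Y_{r/2}$. By Lemma \ref{L.markov},
\[
\E[J_B\mid\FF_{r/2}]=|B|\,e^{-\la_0y}\,e_{r/2}\,I_{s_0,r/2}\;g_r(Y_{r/2}).
\]
The deterministic function $g_r$ depends on $K$, but not on $x$, $y$ or $\mathsf A$. We know nothing about it except that
\[
0\le g_r(w)\le C\kappa_r\,e^{C|w-ar/2|/\sqrt r}.
\]
This follows from the proof of \eqref{one.a}, in which $O_{r/2}$ is now absent.

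Fix $j$ and let $T=r/2-j$. Let $\varphi_T$ be the centred Gaussian density with variance $T$. Under $\widetilde\P$, the process $Y$ killed at $0$ has transition density
\[
\varphi_T(w'-w-aT)\,\big(1-e^{-2ww'/T}\big).
\]
Let $r\uparrow\infty$ with $w$ fixed, and $w'=ar/2+O(\sqrt r)$. Then this density is asymptotic to $U(w)\pi_r(w')$, where
\[
\pi_r(w')=\varphi_{r/2}(w'-ar/2)\quad\text{if }a>0,\qquad \pi_r(w')=\frac{4w'}r\,\varphi_{r/2}(w')\quad\text{if }a=0 .
\]
Set $c_r=\int_0^\infty g_r\pi_r$. The bound on $g_r$ shows that $c_r$ is bounded. By dominated convergence it also shows that
\begin{equation}\label{first}
|B|^{-1}\E[J_B\mid\FF_j]-c_r\,e^{-\la_0y}\,\mathsf m_j(x)\to0\quad\text{in }L^1,
\end{equation}
uniformly in $B$. In the same way, $|B|^{-1}\E[J_B\mid\FF_i]$ has $L^2$ norm at most $e^{Ci}$ for $i\le r/2$. For $i>r/2$ this bound is trivial.

Let $F$ be a bounded Lipschitz function of finitely many variables $\Gamma(\rho)$, with $\rho\in C_c^\infty(D)$. Let $F_j$ be the same function evaluated at $H^{Q_j(x)}$. We have $\Gamma^{Q_j(x)}(\rho)=\sum_{i\ge j}D_i$, where
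\[
D_i=\big(\Gamma^{Q_i(x)}-\Gamma^{Q_{i+1}(x)}\big)(\rho)
\]
is $\FF_{i+1}$-measurable and Gaussian, with standard deviation $O(e^{-2i})$. By the Cauchy--Schwarz inequality,
\[
\E[J_B;|D_i|>e^{-i}]\le|B|\,e^{Ci}\exp(-ce^{2i}).
\]
Hence $\E[|F-F_j|J_B]\le Ce^{-j}|B|$. In the same way, $\E[|F-F_j|\mathsf m_r(x)]\le Ce^{-j}$. We combine these bounds with \eqref{first} and the martingale property of $\mathsf m$. Letting $r\uparrow\infty$ and then $j\uparrow\infty$, we find
\begin{equation}\label{weak}
\E\big[F\,(\NN_r-c_re^{-\la_0y}\mathsf Z_r)\big]\to0 .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.} By Step 2, \eqref{weak} extends to all bounded measurable functions $F$ of $\Gamma$. Pass to a sequence of $r$'s along which $c_r\to c(K)$ for every $K$. Take $F$ supported on $\Omega_K$, and use \eqref{conv} and uniform integrability. This gives
\[
\E[\NN\mid\Gamma]=c(K)\,e^{-\la_0y}Z_\g(\mathsf A)\quad\text{on }\Omega_K .
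\]
The events $\Omega_K$ increase to an almost sure event, and $Z_\g(\mathsf A)>0$. So $c(K)$ is eventually equal to a constant $c_*$. \qed

\section{Proofs of the auxiliary lemmata}\label{sec.aux}

We start with a lower bound on the steepness of the tail of $M_t$. It plays the role of the Lyapunov function of Bramson and Zeitouni \cite{BZ1}. Let $\mathsf G(p)=1-(1-p)^4$.

\begin{lemma}\label{L.steep}
Let $\theta>0$, $\eta\in(0,1]$ and $t\in\TT$. Suppose that $\frac{\theta^2}2\Sigma(t,s)\le(2-\eta)(s-t)$ for all $s\in[t,n]$. Let $p(y)=\P(M_t>y)$ and $L_*=\log(12/\eta)$. Then
\[
-\frac{p'}p\ge\theta\Big(1-\frac1{\log(1/p)-L_*}\Big)\qquad\text{whenever }\log(1/p)>L_*+1 .
\]
\end{lemma}

\begin{proof}
The function $p$ is obtained from $\one_{y<0}$ by alternating the heat flow and the map $\mathsf G$. Put $x=\log(1/p)-L$. Let $\Theta(x)=\theta(1-1/x)$ for $x>1$, and $\Theta(x)=0$ otherwise. We say that $p$ has \emph{level} $L$ if $-p'\ge p\,\Theta(x)$ everywhere.

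\emph{The heat flow for time $s$ raises the level by at most $\theta^2s/2$.} Let $\partial_sp=\frac12p''$ and $L(s)=L+\theta^2s/2$, and set $w=p'+p\,\Theta(x)$. On $\{w>0\}$ we have $x>1$ and $|p'|<p\,\Theta$. Also $\Theta''=-2\Theta'/x$. Hence, on this set,
\[
\partial_sw-\tfrac12w''=-\frac{\theta^2}2p\,\Theta'+\frac{(p')^2}{2p}\Theta'\Big(1+\frac2x\Big)\le\frac{\theta^2}2p\,\Theta'\Big[\Big(1-\frac1x\Big)^2\Big(1+\frac2x\Big)-1\Big]\le0 .
\]
So $w_+$ is a bounded subsolution of the heat equation that vanishes initially. Therefore $w\le0$. This includes the initial condition $\one_{y<0}$, for any $L\ge L_*$.

\emph{The map $\mathsf G$ takes level $L\ge L_*$ to level $L'=L_*\vee(L-\log4+\eta')$, where $\eta'=\eta\log2$.} Put $x'=\log(1/\mathsf G(p))-L'$. We only need to consider $x'>1$, and then $p\le e^{-L_*}\le\eta'/8$. From $\mathsf G(p)\ge4p(1-2p)$ we get $x'\le x-\eta'/2$. Also $p\le e^{-L_*}/x^2$, so that $3p\le\eta'/(2x^2)\le1/x'-1/x$. Since $p\,\mathsf G'(p)/\mathsf G(p)\ge1-3p$,
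\[
-\frac{(\mathsf G\circ p)'}{\mathsf G\circ p}\ge\theta(1-3p)\Big(1-\frac1x\Big)\ge\theta\Big(1-\frac1{x'}\Big).
\]

We iterate the two steps backwards from time $n$. The level at time $t$ is at most
\[
L_*+\sup_{s\in[t,n]}\Big(\frac{\theta^2}2\Sigma(t,s)-(2-\eta)(s-t)\Big)=L_* .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{L.tight}]
Lemma \ref{L.steep} applies to every profile with $\theta=1/\s_+$ and $\eta=1$. So the upper tail of $M_t$ decays at rate at least $\theta/2$ beyond the point where it equals $e^{-L_*-2}$. By (E), the lower tail is Gaussian. This gives the first bound. The second follows because $M_t$ is the maximum of four independent copies of $M_{t+\log2}$, each shifted by a centred Gaussian of bounded variance.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L.top}]
Fix $r$, and pass to a subsequence along which $M_r-m$ converges in law. Let $\mathsf v(z)$ be the limit of $\P(M_r>m-\s_0z)$.

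We first show that $\mathsf v(z)e^{-\g z}$ is non-increasing. Choose $q$ such that $A(q)/q$ is close to $\bar\s_0^2$, and let $t=qn$. By a first moment bound, with probability tending to one all particles at time $t$ lie below $2\sqrt{(t-r)\Sigma(r,t)}$. This level is at most $(\la_0+\e)\Sigma(r,t)$, where $\e$ is small. For a fixed leaf $i$, add to its path the drift $b\,\varsigma^2/\Sigma(r,t)$ on $[r,t]$, with $b>0$. This raises leaf $i$ by $b$, and every other leaf by at most $b$. By the Cameron--Martin formula,
\[
\P(T_i(n)=M_r>y+b)\ge\E\Big[\exp\Big(-\frac{bT_i(t)+b^2/2}{\Sigma(r,t)}\Big);\ T_i(n)=M_r>y\Big].
\]
Sum over $i$, and let $n\uparrow\infty$ and then $\e\downarrow0$. This gives $\mathsf v(z-b/\s_0)\ge e^{-\la_0b}\mathsf v(z)$, as claimed.

Next let $z_0=\g r-\sqrt r$. Let $X_i$ be the positions at time $r$ in the tree with unit variance, and put
\[
\mathsf W_r=\kappa_r\,e^{-(2+\g^2/2)r}\sum_{i:\,X_i\le z_0}e^{\g X_i}.
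\]
There is $c>0$ such that $\P(\mathsf W_r\ge c)\ge2c$ for all large $r$. For $\g<2$, the mean of $\mathsf W_r$ is $\Phi(-1)$, and $\mathsf W_r$ is dominated by the additive martingale, which is uniformly integrable \cite{Bi}. For $\g=2$, $\mathsf W_r$ converges in probability to a positive multiple of the derivative martingale limit \cite{AS,Ma}.

Choose $K$ such that $\P(M_0>m+K)\le c/2$. The branching property and the monotonicity of $\mathsf v(z)e^{-\g z}$ give
\[
1-\frac c2\le\E\prod_i\big(1-\mathsf v(X_i-K/\s_0)\big)\le\E\exp\Big(-\mathsf v(z_0)\,e^{-\g z_0-\la_0K}\sum_{i:\,X_i\le z_0}e^{\g X_i}\Big).
\]
Hence
\[
\mathsf v(z_0)\le C\kappa_r\,e^{\g z_0-(2+\g^2/2)r}.
\]
By monotonicity, this proves \eqref{Xi} for $z\ge z_0$. It also shows that $\mathsf v(z_0)\le e^{-c\sqrt r}$.

For $z<z_0$ we use Lemma \ref{L.steep}. By the definition of $\bar\s_0$ and the continuity of $\s$ at $0$, we have $\Sigma(r,s)\le(\bar\s_0^2+o(1))(s-r)$, uniformly in $s$. So the lemma applies for large $n$, with $\eta=r^{-1/2}$ and $\theta=\la_0(1-\eta)$. Where $p\le e^{-c\sqrt r}$, it gives $-p'/p\ge\la_0-C/\sqrt r$. Thus $\mathsf v(z)\le\mathsf v(z_0)\,e^{-(\g-C/\sqrt r)(z_0-z)}$, which is \eqref{Xi}.
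\end{proof}

\begin{proof}[Proof of Lemma \ref{L.free}]
Fix $\theta\in(\beta_0,\beta)$. Then $\frac{\theta^2}2\Sigma(s,n)\ge(2+\e)(n-s)$ for some $\e>0$. We first show that
\begin{equation}\label{tailF}
\P(F_t^\beta>y)\le C\,\P(M_t>y)\qquad\text{for }y<y_*:=\theta\Sigma(t,n).
\end{equation}
The root lies above the curve $s\mapsto y-\theta\Sigma(s,n)$. Stop each line of descent when it first hits this curve. Every leaf that ends below $y$ has a stopped ancestor.

Let $w$ be a particle stopped at time $s$. It has $\mathsf n\asymp e^{2(n-s)}$ descendants at time $n$. Put $\Sigma=\Sigma(s,n)$ and $a_w=\mathsf n\,e^{-\theta^2\Sigma/2}(1+\Sigma)^{-1/2}$. Let $S$ be the number of its descendants that end in $(y,y+1]$. Tilting by $\theta$ gives
\[
\E\sum_{i\succ w}e^{\beta(T_i(n)-y)}\one_{T_i(n)\le y}\le Ca_w,\qquad \E S\ge ca_w .
\]
We have $\P(S>0)=\E S\cdot\widehat\E[1/S]$, where under $\widehat\E$ one marked descendant is conditioned to end in $(y,y+1]$. Its height above the curve is a Brownian bridge from $0$ to a point of $(0,1]$. Let $h_j$ be this height at a branching time $j$. The subtrees that branch off at time $j$ contribute to $S$ at most $Ce^{\theta h_j-\e(n-j)}$ in conditional mean. For small $\kappa>0$ this gives
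\[
\widehat\E S^\kappa\le1+C\sum_j\exp\Big(-\kappa\e(n-j)+\tfrac12\kappa^2\theta^2\Sigma(j,n)\Big)\le C .
\]
By Jensen's inequality, $\P(S>0)\ge ca_w$. Conditioning on the stopped particles, we obtain
\[
\P(F_t^\beta>y,\ M_t\le y)\le\E\Big[1\wedge C\sum_wa_w\Big],\qquad \P(M_t>y)\ge\E\Big[1-e^{-c\sum_wa_w}\Big].
\]
This proves \eqref{tailF}.

The first moment bound gives $\E M_t\le y_*-cn$. By \eqref{tailF} and Lemma \ref{L.tight}, the median of $F_t^\beta$ is at most $\E M_t+C$. Gaussian concentration then gives $\E(F^\beta_t-y_*)_+=o(1)$. Integrating \eqref{tailF} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L.cap}]
Let $f\ge0$ be a function of the path of one particle. Let $f_k$ be its conditional expectation given the first $k$ generations, and put
\[
\mathcal I(f)=\sum_{k=0}^J4^{-k}\,\E f_k^2 .
\]
The second moment method, applied to the sum of $f$ over all leaves, gives
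\begin{equation}\label{second}
\P(\text{some path has }f>0)\ge c\,(\E f)^2/\mathcal I(f).
\end{equation}

The same bound holds for $\xi$, if $f$ depends only on the $J$ increments. Indeed, let $|u-v|\in[2^{J-k-1},2^{J-k})$. Then the increments at $u$ and $v$ are independent after generation $k$. So, by the Cauchy--Schwarz inequality,
\[
\E f(u)f(v)=\E f_k(u)f_k(v)\le\E f_k^2 .
\]
For each $u$ there are at most $C4^{J-k}$ such $v$.

We now construct an optimal $f$. Consider the ancestor in generation $j$ of a given leaf. Let $p_j$ be the probability, given its position, that a specified child of it has a descendant above $y$. Put
\[
q_j=\frac{\mathsf G(p_j)}{4p_j},\qquad f=4^J\,\one_{T(n)>y}\prod_{j<J}q_j .
\]
Backward induction gives $f_k=4^k\,\mathsf G(p_k)\prod_{j<k}q_j$ for $k<J$. In particular $\E f=\P(M_t>y)$. Since $1-q_k\ge\frac34p_k\ge\frac3{16}\mathsf G(p_k)$, a telescoping sum shows that
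\[
\sum_k4^{-k}f_k\le1+\frac{16}3\sum_{k<J}(1-q_k)\prod_{j<k}q_j\le7 .
\]
Hence $\mathcal I(f)=\E\big[f\sum_k4^{-k}f_k\big]\le7\,\E f$. With \eqref{second}, this proves the assertion for $\xi$.

For BBM, let $f_s$ be the conditional expectation of $f$ given the path up to time $s$. The many-to-two formula gives \eqref{second} with
\[
\int_0^ne^{-2s}\E f_s^2\,ds+e^{-2n}\E f^2
\]
in place of $\mathcal I(f)$. The two quantities are comparable, because $\E f_s^2$ is increasing. This gives the lower bound for BBM.

For the upper bound, let $p_s$ be the probability that a BBM started at time $s$ from the current position of the path ends with its maximum above $y$. Take $f=\one_{T(n)>y}\exp\big(2\int_0^n(1-p_s)\,ds\big)$. By the F-KPP equation,
\[
f_s=p_s\exp\Big(2\int_0^s(1-p_{s'})\,ds'\Big).
\]
Hence $\int_0^ne^{-2s}f_s\,ds\le\frac12$ and $e^{-2n}f\le1$. So $\mathcal I(f)\le C\,\E f=C\,\P(M^{\rm BBM}>y)$. Now apply \eqref{second} to the four-ary tree.
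\end{proof}

\begin{proof}[Proof of Lemma \ref{L.resp}]
Let $0<\beta<\la_1$, and let $q$ minimise $2q-\frac{\beta^2}2A(q)$ on $[0,1]$. By the definition of $\bar\s_1$ we have $q<1$. Let $t\in\TT$ be closest to $qn$. Then $\frac{\beta^2}2\Sigma(t,s)\le2(s-t)+C$ for all $s\ge t$, also for the reduced profile.

Apply \eqref{second} to the tree with the reduced profile started at $t$. Take $f=\exp(\beta T(n)-\frac{\beta^2}2\Sigma(t,n))$, restricted to paths that stay within $n^{2/3}$ of $\beta\Sigma(t,\cdot)$. Then $\E f\to1$ and $f_k\le C4^ke^{\beta n^{2/3}}$. So the maximum $M^\eta_t$ of this tree exceeds $\beta\Sigma(t,n)-n^{2/3}$ with probability at least $e^{-Cn^{2/3}}$. By Gaussian concentration,
\[
\E M_t^\eta\ge\beta\Sigma(t,n)-o(n).
\]

From now on $\Sigma$ refers to the original profile. Let $\tau=(2\eta-\eta^2)\Sigma(n-\ell,n)$ be the variance that was removed. Multiply the reduced profile on $[t,n]$ by $1+\delta$, where
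\[
(1+\delta)^2\big(\Sigma(t,n)-\tau\big)=\Sigma(t,n).
\]
For large $n$, the resulting tree has variance at most $\Sigma(s,n)$ on $[s,n]$, for every $s$. By (SF), its expected maximum is at most $m$.

We bound this expected maximum from below by evaluating at the leaf that attains $M_0^\eta$. The displacement of that leaf after time $t$ is at least $M_0^\eta-\max_iT_i(t)$. By the branching property, this has mean at least $\E M^\eta_t$. Hence
\[
m\ge\E M_0^\eta+\delta\,\E M_t^\eta\ge\E M_0^\eta+\beta\tau/2-o(1).
\]
Since $\tau\to(2\eta-\eta^2)\s_1^2\ell$, the lemma follows on letting $\beta\uparrow\la_1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} E. A\"\i d\'ekon and Z. Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014).
\bibitem{ABGH} A. Alban, A. Bovier, A. Gros and L. Hartung. From 1 to infinity: the log-correction for the maximum of variable-speed branching Brownian motion. arXiv:2405.03580.
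\bibitem{AO} L.-P. Arguin and F. Ouimet. Extremes of the two-dimensional Gaussian free field with scale-dependent variance. \emph{ALEA} 13 (2016).
\bibitem{AZ} L.-P. Arguin and O. Zindy. Poisson--Dirichlet statistics for the extremes of the two-dimensional discrete Gaussian free field. \emph{Electron. J. Probab.} 20 (2015).
\bibitem{BJRV} J. Barral, X. Jin, R. Rhodes and V. Vargas. Gaussian multiplicative chaos and KPZ duality. \emph{Comm. Math. Phys.} 323 (2013).
\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres. Martin capacity for Markov chains. \emph{Ann. Probab.} 23 (1995).
\bibitem{Be} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{Bi} J. D. Biggins. Martingale convergence in the branching random walk. \emph{J. Appl. Probab.} 14 (1977).
\bibitem{BL1} M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345 (2016).
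\bibitem{BL2} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).
\bibitem{BL3} M. Biskup and O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BH1} A. Bovier and L. Hartung. The extremal process of two-speed branching Brownian motion. \emph{Electron. J. Probab.} 19 (2014).
\bibitem{BH2} A. Bovier and L. Hartung. Variable speed branching Brownian motion 1. Extremal processes in the weak correlation regime. \emph{ALEA} 12 (2015).
\bibitem{BK} A. Bovier and I. Kurkova. Derrida's generalized random energy models 2: models with continuous hierarchies. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016).
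\bibitem{BZ1} M. Bramson and O. Zeitouni. Tightness for a family of recursion equations. \emph{Ann. Probab.} 37 (2009).
\bibitem{BZ2} M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988).
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42 (2014).
\bibitem{Eh} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983).
\bibitem{FZ} M. Fang and O. Zeitouni. Slowdown for time inhomogeneous branching Brownian motion. \emph{J. Stat. Phys.} 149 (2012).
\bibitem{Fe} M. Fels. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: sub-leading order and exponential tails. arXiv preprint (2019).
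\bibitem{FH1} M. Fels and L. Hartung. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: convergence of the maximum in the regime of weak correlations. \emph{ALEA} 18 (2021).
\bibitem{FH2} M. Fels and L. Hartung. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: extremal process in the weakly correlated regime. arXiv preprint (2020).
\bibitem{HRV} Y. Huang, R. Rhodes and V. Vargas. Liouville quantum gravity on the unit disk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).
\bibitem{Ly} R. Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.} 20 (1992).
\bibitem{Ma} T. Madaule. First order transition for the branching random walk at the critical parameter. \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{MZ} P. Maillard and O. Zeitouni. Slowdown in branching Brownian motion with inhomogeneous variance. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016).
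\bibitem{Mal} B. Mallein. Maximal displacement of a branching random walk in time-inhomogeneous environment. \emph{Stochastic Process. Appl.} 125 (2015).
\bibitem{Ou} F. Ouimet. Geometry of the Gibbs measure for the discrete 2D Gaussian free field with scale-dependent variance. \emph{ALEA} 14 (2017).
\bibitem{Po} E. Powell. Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation. \emph{Electron. J. Probab.} 23 (2018).
\bibitem{Vi} R. A. Vitale. Some comparisons for Gaussian processes. \emph{Proc. Amer. Math. Soc.} 128 (2000).
\end{thebibliography}

\end{document}
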